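\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\To}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fI}{\mathfrak I}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\fW}{\mathfrak W}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\sF}{\mathsf F}
\newcommand{\sH}{\mathsf H}
\newcommand{\sC}{\mathsf C}
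\newcommand{\bx}{\mathbf x}
\newcommand{\be}{\mathbf e}
\newcommand{\hsl}{\widehat{\mathfrak{sl}}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SD}{SD}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Strange Duality for Higgs Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a compact Riemann surface of genus at least two, and let $S$ be the ruled surface compactifying $T^*X$. For $n,k\geq 2$ we compare level $k$ theta functions of rank $n$ Higgs bundles on $X$ with level $n$ theta functions of rank $k$ instantons on $S$. We prove that their weight $j$ parts are canonically dual whenever the instanton number is at least $j$. Consequently, instantons provide explicit generators for the quantization of the Higgs moduli space, and the automorphism equivariant Hitchin index is a stable character of instanton moduli spaces.
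\end{abstract}

\section{Introduction}

Fix a smooth projective complex curve $X$ of genus $g\geq2$ with canonical bundle $K$, integers $n,k\geq2$, and a line bundle $\Lambda$ of degree $d$ with $n\mid kd$. Put $d'=k(g-1)-kd/n$. For a family $C$ of complexes on $X$, write $\vartheta(C)=\det R\Gamma(X,C)^{-1}$. If $R\Gamma(X,C)$ has amplitude $[0,1]$ and Euler characteristic zero, this line bundle has a canonical section $\theta(C)$.

Let $\fN$ be the stack of rank $n$ bundles $E$ with an isomorphism $\det E\cong\Lambda$, and let $L=\vartheta(E)$. Let $\fH$ be the stack of Higgs bundles $(E,\Phi)$ with $E\in\fN$, with no condition on $\tr\Phi$. The torus $\To=\C^*$ scales $\Phi$. We study the finite dimensional spaces
\[
R_j=\{s\in H^0(\fH,L^k): s\text{ is homogeneous of degree $j$ in }\Phi\}.
\]
The condition $n\mid kd$ is needed for these spaces to be non-zero.

Let $\pi:S\to X$ be obtained by adding a section $X_\infty$ at infinity to $T^*X$, and let $\mathfrak f$ be the class of a fibre. A Higgs bundle is the same as a pure one-dimensional sheaf $F$ on $S$, supported away from $X_\infty$, with $\pi_*F=E$.

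\begin{definition}
An instanton of charge $m$ is a torsion-free sheaf $\E$ on $S$ of rank $k$, with $c_1\equiv-d'\mathfrak f$ and $c_2=m$, which is trivial on the general fibre of $\pi$. The stack of these sheaves is denoted by $\fI_m$.
\end{definition}

We have $\chi(\E,F)=0$ and $\Ext^2(\E,F)=0$. The line bundle $\det R\Hom(\E,F)^{-1}$ on $\fH\times\fI_m$ therefore has a canonical $\To$-invariant section $\theta$, which vanishes where $\Hom(\E,F)\neq0$. This line bundle splits as $L^k\boxtimes\Theta$, see Section~\ref{sec:family}. We linearize $\Theta$ by restricting to a point of $\fH$ with $\Phi=0$. Let $I_{m,j}\subset H^0(\fI_m,\Theta)$ be the weight space whose weight is opposite to that of $R_j$. The degree $j$ part $\theta_j\in R_j\otimes I_{m,j}$ of $\theta$ defines a map
\[
\SD:R_j^*\longrightarrow I_{m,j}.
\]

\paragraph*{Strange Duality.}
For $m=j=0$ this is the classical strange duality map, which exchanges rank and level for vector bundles on $X$. It is an isomorphism by the work of Belkale \cite{Be} and Marian and Oprea \cite{MO}. Oudompheng \cite{Ou} proved the parabolic version. The construction of such maps on surfaces is due to Le Potier \cite{LP}. For pairings between one-dimensional sheaves and sheaves of higher rank on rational surfaces, see G\"ottsche and Yuan \cite{GY,Yu}. Losev, Moore, Nekrasov and Shatashvili \cite{LMNS} proposed to regard sections on instanton moduli spaces as four-dimensional conformal blocks.

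\paragraph*{The Hitchin Index.}
The dimensions of the $R_j$ are given by the equivariant Verlinde formula. It was predicted from complex Chern--Simons theory by Gukov and Pei \cite{GP} and proved in \cite{AGP,HL}; see \cite{Tr} for recent residue formulas. Andersen and Misteg\aa rd \cite{AM} refined the dimension to the trace of an automorphism of $X$. In rank two, and for automorphisms of odd prime order, they expressed this trace through intersection numbers. Their aim is to extend to Higgs bundles the theory of Verlinde spaces that underlies quantum topology.

These works compute characters. We identify the representations themselves. To our knowledge, no duality exchanging rank and level was previously known for them.

\subsection{The Duality}

\begin{theorem}\label{thm:main}
The map $\SD:R_j^*\to I_{m,j}$ is an isomorphism for all $m\geq j\geq0$.
\end{theorem}

Some lower bound on $m$ is necessary, since $I_{m,j}=0$ for $j>nm$. We make no assertion for $m<j$. The theorem describes every weight space on the Higgs side, on every curve of genus at least two.

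\begin{corollary}\label{cor:span}
The sections $\theta(\,\cdot\,,\E)$, for instantons $\E$ of all charges, span $\bigoplus_jR_j$. For $m\geq j$, the space $I_{m,j}$ is independent of $m$ and is spanned by the sections $\theta_j(E,\Phi)$ attached to Higgs bundles.
\end{corollary}

\subsection{Correlation Functions}

The proof uses a description of $R_j^*$ by conformal blocks with moving marked points. Let $\mathcal P$ be the set of partitions $\lambda=(\lambda_1\geq\dots\geq\lambda_\ell>0)$ of $j$ with $\lambda_1\leq n$, ordered lexicographically. Let $\mathfrak S_\lambda\subset\mathfrak S_\ell$ be the stabilizer of $\lambda$, and put $X^\lambda=X^\ell/\mathfrak S_\lambda$. The map $\bx\mapsto\sum\lambda_ax_a$ is a finite morphism $\iota_\lambda$ from $X^\lambda$ to the symmetric power $X^{(j)}$. For distinct points $x_a$, define
\[
B_\lambda(\bx)=H^0\Big(\fN,\,L^k\otimes\bigotimes_{a=1}^\ell\End(\wedge^{\lambda_a}E_{x_a})\otimes K_{x_a}^{-\lambda_a}\Big).
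\]

\begin{theorem}\label{thm:sheaf}
There is a coherent sheaf $\cC$ on $X^{(j)}$ with $H^0(X^{(j)},\cC)=R_j^*$. It has a filtration indexed by $\mathcal P$ with quotients $\iota_{\lambda*}\cC_\lambda$. Here $\cC_\lambda$ is a vector bundle on $X^\lambda$ whose fibre at distinct points is $B_\lambda(\bx)^*$.
\end{theorem}

\subsection{Automorphisms}

Suppose that $\gcd(n,d)=1$. Let $\mathcal M$ be the moduli space of stable trace-free Higgs bundles with determinant $\Lambda$, and let $\mathcal L$ be the descent of $L^n$ to $\mathcal M$. An automorphism $f$ of $X$ with a lift to $\Lambda$ acts on $L$ and on $\det R\Hom(\E,F)$, hence on $\mathcal L$ and $\Theta$. As in \cite{AM}, let $\chi_\To(\mathcal M,\mathcal L^{k/n},f)$ be its graded alternating trace on cohomology, where degree $j$ in $\Phi$ has weight $t^{-j}$.

\begin{corollary}\label{cor:index}
For every such $f$ and every $m\geq0$, we have modulo $t^{-m-1}$
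\[
\chi_\To(\mathcal M,\mathcal L^{k/n},f)\equiv
\det\big(1-t^{-1}f\mid H^1(X,\cO)\big)\sum_{j\geq0}\tr(f^{-1}\mid I_{m,j})\,t^{-j}.
\]
\end{corollary}

For $n=2$ this covers all positive levels of the index of \cite{AM}. A different linearization multiplies the index by a monomial in $t$. By Proposition~\ref{pro:stable}, for $m\geq1$ the right hand side can be computed on a moduli space of stable sheaves on $S$.

\subsection{Organization}

Section~\ref{sec:chains} extends the classical vanishing and duality theorems to chains of Hecke modifications. Section~\ref{sec:higgs} proves Theorem~\ref{thm:sheaf}. In Section~\ref{sec:inst} we show that the leading component of a section of $\Theta$ is a theta function of chains, and we deduce Theorem~\ref{thm:main}. Section~\ref{sec:index} treats the corollaries.

\section{Chains of Hecke Modifications}\label{sec:chains}

\subsection{Preliminaries}

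Let $\fB$ be the stack of bundles of rank $k$ and degree $d'$. Let $\fX$ denote a stack of rank $r$ bundles with fixed determinant or with fixed degree, and put $G=\SL_r$ or $G=\GL_r$ accordingly. Regular functions on $\fX$ are constant, so isomorphisms of line bundles are unique up to a scalar. We suppress constant lines, and we choose a basis of $L_E$ whenever we evaluate at $E\in\fN$.

For $E\in\fN$ and a family $C$ of perfect complexes of rank $k$, the formula for the determinant of cohomology of a tensor product \cite{De} gives
\begin{equation}\label{eq:split}
\vartheta(E\otimes C)\cong L^k\boxtimes\big(\vartheta(C)^{n-1}\otimes\vartheta(\Lambda\otimes C)\big).
\end{equation}

\begin{lemma}\label{lem:coh}
Let $Y$ be a smooth variety, $\cF$ a vector bundle on $\fX\times Y$, and $p$ the projection to $Y$. Then each $R^qp_*\cF$ is coherent. If no $\cF_y$ has higher cohomology, then $Rp_*\cF$ is a vector bundle with fibres $H^0(\fX,\cF_y)$.
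\end{lemma}

\begin{proof}
We approximate $\fX$ by matrix divisors, as in \cite{BGL}. Assume $Y$ is affine. Choose an open $\fX_0\subset\fX$ of finite type whose complement has codimension at least $q+2$. Restriction to $\fX_0$ does not change $R^qp_*\cF$, which is therefore quasi-coherent.

For a line bundle $A$ of large degree, the maps $E\to A^{\oplus r}$ form a vector bundle over $\fX_0$. Evaluation at $q+2$ points shows that the non-injective maps have codimension at least $q+2$. Hence pullback on $H^q$ to the space of injective maps over $\fX_0$ is injective. A fortiori, so is pullback to the space of injective maps over all of $\fX$. The image is invariant under scaling of the map. The latter space is a projective Quot scheme if $G=\GL_r$, and a $\C^*$-bundle over a closed subscheme of one if $G=\SL_r$. In both cases its invariant cohomology is a finite $\cO(Y)$-module. This proves coherence.

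The Koszul resolution of $\C_y$ gives $Rp_*\cF\otimes^{\mathbf L}\C_y=R\Gamma(\cF_y)$. The last assertion follows from Nakayama's lemma.
\end{proof}

Fix a finite set $P\subset X$ with a formal coordinate $z$ at each point, and put $O=\C[[z]]$. We write as if $P$ were a single point. In general one takes products of groups and varieties, and tensor products of modules, over $P$. A $G(O)$-module $T$ defines a bundle $\underline T$ on $\fX$.

Let $\sF_r^c$ be the span, in the semi-infinite wedge space, of the Pl\"ucker vectors of the $O$-lattices of index $c$ in $\C((z))^r$. It is an irreducible integrable $\hsl_r$-module of level one. The scalars $1+zO$ act trivially on it, and $\C^*$ acts by a character.

A full flag in a fibre of a rank $k$ bundle $W$ defines increasing lattices $W^{(b)}$, $b\in\Z$, where $W^{(0)}$ is the completed stalk and $W^{(b+k)}=z^{-1}W^{(b)}$. A \emph{shape} is a sequence of integers $y_1\geq\dots\geq y_n\geq y_1-k$. Given flags in $E$ and $W$, let $(E\otimes W)_y$ be the modification of $E\otimes W$ with lattice
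\begin{equation}\label{eq:shape}
\bigoplus_{i=1}^ne_i\otimes W^{(y_i)},
\end{equation}
where $(e_i)$ is any formal frame adapted to the flag in $E$. We use three known results.

\begin{itemize}
\item[(A)] Teleman \cite{Te}. If $G=\SL_r$ and $T$ is an irreducible $\SL_r$-module of level at most $a$, then $\vartheta^a\otimes\underline T^*$ has no higher cohomology on $\fX$.

\item[(B)] Oudompheng \cite[Theorem 4.10]{Ou}. Let $E$ range over flagged bundles in $\fN$, and $W$ over flagged rank $k$ bundles of a degree for which $\chi((E\otimes W)_y)=0$. Then $\vartheta((E\otimes W)_y)$ is an exterior product of two line bundles, and $\theta((E\otimes W)_y)$ is a non-degenerate tensor in their spaces of sections.

\item[(C)] The branching rule \cite{Fr,ABI}. As a module over $\hsl_n\oplus\hsl_k$, we have $\sF^0_{nk}=\bigoplus_yH_y\otimes H'_y$, summed over the shapes with $\sum y_i=0$. The factors are irreducible of levels $k$ and $n$, and $H_y$ has highest weight $y$. The Pl\"ucker vector of \eqref{eq:shape} is a highest weight vector, since this lattice is stable under both Iwahori groups.
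\end{itemize}

Statements (A) and (B) are often given for trivial determinant and for Young diagrams in a rectangle. The forms above reduce to that case by adding marked points and shifting the indices of the periodic flags.

\subsection{Vanishing}

For dominant coweights $\nu_1,\dots,\nu_a$ of $\GL_r$, let $Z=Z(\nu_1,\dots,\nu_a)$ be the variety of chains of lattices $(\Omega_1,\dots,\Omega_a)$ in which $\Omega_i$ has position at most $\nu_i$ relative to $\Omega_{i-1}$, with $\Omega_0=O^r$. It embeds in $\mathbb P(\sF_r^{c_1}\otimes\dots\otimes\sF_r^{c_a})$, where $c_i$ is the index of $\Omega_i$. Let $\langle Z\rangle$ be its linear span.

For $a=1$ it is a Schubert variety. Recall that Schubert varieties in affine flag varieties are normal with rational singularities. Dominant line bundles on them have no higher cohomology, and their sections are dual to Demazure modules \cite{Ku,Ma,Fa}.

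\begin{lemma}\label{lem:chain}
The variety $Z$ is normal with rational singularities. We have $H^0(Z,\cO(1))=\langle Z\rangle^*$ and $H^q(Z,\cO(1))=0$ for $q>0$.
\end{lemma}

\begin{proof}
Locally, $Z$ is a product of Schubert varieties. Let $Z'\supset Z$ be obtained by enlarging the $\nu_i$. It has a Bott--Samelson resolution in which the subvariety given by a subword maps onto $Z$. In positive characteristic this resolution is Frobenius split compatibly with such subvarieties \cite{Ma,Fa}. Hence $Z\subset Z'$ is compatibly split. Since $\cO(1)$ is ample, its higher cohomology vanishes and restriction from $Z'$ to $Z$ is surjective, also in characteristic zero \cite[\S\S1.2, 1.6]{BK}.

Choose $Z'$ to contain the product of Schubert varieties $\prod_iZ(\nu_1+\dots+\nu_i)$. This product contains $Z$, and all sections on it are restrictions of linear forms.
\end{proof}

Let $\cN$ be the product of $\vartheta^a$ with a line bundle pulled back by the determinant map of $\fX$. The fibration $\fZ\to\fX$ associated with $Z$ parametrizes chains of modifications $(E_0;E_1,\dots,E_a)$. Put $\cN_Z=\cN\otimes\cO(1)$. Up to the same pullback, this is $\bigotimes_{i=1}^a\vartheta(E_i)$.

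\begin{definition}
For a union $M$ of finite dimensional algebraic $G(O)$-modules $T$, put
\[
\sH_q(M)=\varinjlim_{T\subset M}H^q(\fX,\cN\otimes\underline T^*)^*.
\]
\end{definition}

This functor commutes with direct sums. Let $M_Z$ be the span of the $\SL_r(\C((z)))$-translates of $Z$. It is an $\hsl_r$-submodule of $\bigotimes_i\sF_r^{c_i}$, and hence a direct sum of irreducible integrable modules of level $a$.

\begin{lemma}\label{lem:propagate}
We have $\sH_q(M_Z)=H^q(\fZ,\cN_Z)^*$. If $H$ is an irreducible integrable highest weight module of level $a$ with top component $T$, then $\sH_q(H)=\sH_q(T)$. When $G=\GL_r$, we let $1+zO$ act trivially on $H$ and $\C^*$ by any character.
\end{lemma}

\begin{proof}
Let $Z_\nu$ be obtained by replacing $\nu_1$ with $\nu\geq\nu_1$. The spaces $\langle Z_\nu\rangle$ exhaust $M_Z$. By Lemma~\ref{lem:chain},
\[
\sH_q(\langle Z_\nu\rangle)=H^q(\fZ_\nu,\cN_{Z_\nu})^*.
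\]
Now forget $E_0$. This fibres $\fZ_\nu$ in Schubert varieties over the stack of chains $(E_1,\dots,E_a)$, which does not depend on $\nu$. The line bundle is pulled back from that stack. Hence all transition maps in the limit are isomorphisms.

For $H$, use the preimages of the Schubert varieties in the affine flag variety. Their Demazure modules exhaust $H$, and the first one is $T$. The associated stacks parametrize $E_0$, $E_1$ and a flag in $E_1$. Up to a pullback by the determinant, the line bundle is a product of $a$ factors $\vartheta(E_1^{(b)})$. We conclude by forgetting $E_0$ as before.
\end{proof}

\begin{proposition}\label{pro:vanish}
If $G=\SL_r$, then $H^q(\fZ,\cN_Z)=0$ for $q>0$.
\end{proposition}

\begin{proof}
Decompose $M_Z$ into irreducible modules, and apply Lemma~\ref{lem:propagate} and (A).
\end{proof}

\subsection{Theta Functions of Chains}

Take $\fX=\fB$, $a=n$ and all $c_i=0$. Let $\cN=\vartheta(E\otimes W)$, which is independent of $E\in\fN$ by \eqref{eq:split}. Fix a formal trivialization of $\Lambda$ at $P$. All frames $\be=(e_1,\dots,e_n)$ of $E$ are required to induce it. For a chain $(W_0;W_1,\dots,W_n)$, let $\cG(E,\be)$ be the modification of $E\otimes W_0$ with lattice $\bigoplus_ie_i\otimes W_i$ at $P$.

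\begin{proposition}\label{pro:span}
The sections $\theta(\cG(E,\be))$ span $H^0(\fZ,\cN_Z)$.
\end{proposition}

\begin{proof}
A frame $\be$ identifies the modifications of $E\otimes W$ at $P$ with the fibration over $\fB$ associated with the Grassmannian of lattices in $\C^n\otimes\C((z))^k$. The canonical sections of the modified bundles, over the Schubert varieties of index zero, define a functional $\eta_{E,\be}$ on $\sH_0(\sF^0_{nk})$. We claim that the common kernel $J$ of these functionals is zero.

The central extension of $\SL_n(\C((z)))$ commutes with $\GL_k(O)$, so it acts on $\sH_0(\sF^0_{nk})$. Moving a lattice by a loop has the same effect as regluing $E$ by that loop. Thus the group permutes the $\eta_{E,\be}$ up to scalars, and $J$ is an $\hsl_n$-submodule. By (C) and Lemma~\ref{lem:propagate},
\[
\sH_0(\sF^0_{nk})=\bigoplus_yH_y\otimes N_y^*,
\]
where $N_y$ is the space of sections on flagged rank $k$ bundles in (B). The $H_y$ are irreducible and pairwise non-isomorphic. If $J\neq0$, it therefore contains $v_y\otimes\xi$ with $v_y$ of highest weight and $\xi\neq0$. But
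\[
\eta_{E,\be}(v_y\otimes\xi)=\xi\big(\theta((E\otimes\,\cdot\,)_y)\big),
\]
and by (B) this is non-zero for some $(E,\be)$. The claim follows.

Taking direct sums of lattices gives $M_Z\subset(\sF_k^0)^{\otimes n}\subset\sF^0_{nk}$. By complete reducibility, $M_Z$ has an $\hsl_k$-stable complement, which is also $\GL_k(O)$-stable. Hence $H^0(\fZ,\cN_Z)^*=\sH_0(M_Z)$ injects into $\sH_0(\sF^0_{nk})$. The restriction of $\eta_{E,\be}$ to it is $\theta(\cG(E,\be))$. These restrictions have no common kernel, so they span.
\end{proof}

\section{Correlation Functions}\label{sec:higgs}

Symmetric powers of the curve are used to study $R_j$ in the vanishing theorems of \cite{FT} and of Teleman's appendix to \cite{HL}. The method of filtering by restriction to diagonals comes from \cite{FS}.

\subsection{The Filtration}

Let $\mathbb S$ be the vector bundle on $\fN\times X^{(j)}$ given by the invariant direct image of $(\End E\otimes K)^{\boxtimes j}$. Similarly, let $\mathbb V_\lambda$ on $\fN\times X^\lambda$ be the invariant direct image of the exterior product of the bundles $\End(\wedge^{\lambda_a}E)\otimes K^{\lambda_a}$. Restriction to a partial diagonal, followed by antisymmetrization, gives a map
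\[
\rho_\lambda:\mathbb S\to\iota_{\lambda*}\mathbb V_\lambda,\qquad
\rho_\lambda(\Phi^{\boxtimes j})=\bigotimes_a\wedge^{\lambda_a}\Phi(x_a).
\]
Put $\mathbb S_{\leq\lambda}=\bigcap_{\lambda'>\lambda}\ker\rho_{\lambda'}$. Since $\rho_{(1^j)}$ is the identity, these subsheaves filter $\mathbb S$ with quotients $\rho_\lambda(\mathbb S_{\leq\lambda})$.

Let $\mu=(\mu_1\geq\dots\geq\mu_n\geq0)$ be the transpose of $\lambda$, so that $\mu_1=\ell$. Let $U\subset X$ be an affine open set with a frame $\be$ of $E$ and a trivialization $\omega$ of $K$. Let $w$ be the section of $\mathbb V_\lambda$ whose $a$-th factor is $\omega^{\lambda_a}$ times the coordinate projection onto $e_1\wedge\dots\wedge e_{\lambda_a}$.

\begin{lemma}\label{lem:diag}
Let $\Phi=\diag(t_1h_1,\dots,t_nh_n)\,\omega$ with $h_i\in\cO(U)$. The coefficient of $t_1^{\mu_1}\cdots t_n^{\mu_n}$ in $\Phi^{\boxtimes j}$ lies in $\mathbb S_{\leq\lambda}$. Its image under $\rho_\lambda$ is $h\,w$, where
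\[
h(\bx)=\prod_{i=1}^n\prod_{a\leq\mu_i}h_i(x_a).
\]
Functions of this form span $\cO(U^\lambda)$.
\end{lemma}

\begin{proof}
The image under $\rho_{\lambda'}$ is a sum over matrices with entries in $\{0,1\}$, row sums $\mu$ and column sums $\lambda'$. There are none unless $\lambda$ dominates $\lambda'$. For $\lambda'=\lambda$ there is exactly one, with entry $1$ in position $(i,a)$ if and only if $a\leq\mu_i$.

The functions $h$ span the pullback of $\cO(\prod_iU^{(\mu_i)})$ under $\bx\mapsto(x_1+\dots+x_{\mu_i})_i$. This map is a proper monomorphism on $U^\lambda$, and hence a closed embedding.
\end{proof}

\begin{proposition}\label{pro:weyl}
We have $\rho_\lambda(\mathbb S_{\leq\lambda})=\iota_{\lambda*}\mathbb G_\lambda$ for a locally free subsheaf $\mathbb G_\lambda\subset\mathbb V_\lambda$, equal to $\mathbb V_\lambda$ over distinct points. For every $\bx\in X^\lambda$, the bundle $L^k\otimes\mathbb G_\lambda^*|_{\bx}$ on $\fN$ has no higher cohomology.
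\end{proposition}

\begin{proof}
The first assertion is \'etale local. Trivializing $E$ and $K$ near the points, we may replace $X$ by the affine line. Then $\mathbb S$ is the space of symmetric $j$-tensors in $\End(\C^n)[z]$, and the $\rho_\lambda$ are maps of graded $\mathfrak{sl}_n[z]$-bimodules.

Put $A=\C[z_1,\dots,z_\ell]^{\mathfrak S_\lambda}$. Let $\mathbb W_\mu$ be the global Weyl module with scalars extended to $A$. It is the universal integrable module over $\mathfrak{sl}_n[z]$ and $A$ generated by a highest weight vector on which the $i$-th simple coroot times $z^b$ acts by $\sum_{\lambda_a=i}z_a^b$. Let $\mathbb W^o_\mu$ be the analogous right module. We recall three facts.
\begin{enumerate}
\item The $A$-module $\mathbb W_\mu$ is free of rank $\prod_a\binom n{\lambda_a}$. Its fibre at $\bx$ is a tensor product of local Weyl modules, one for each distinct point of $\bx$ \cite{CL,CFK}.
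\item Each local Weyl module is a level one Demazure module $\langle Z(\nu)\rangle$ \cite{CL}.
\item The spaces $\mathbb S$ and $\bigoplus_\lambda\mathbb W_\mu\otimes_A\mathbb W_\mu^o$ have the same graded dimension \cite[Theorem B]{FKM}.
\end{enumerate}

Let $\mathbb G_\lambda\subset\mathbb V_\lambda$ be the bimodule generated by $Aw$. It is a quotient of $\mathbb W_\mu\otimes_A\mathbb W^o_\mu$. Over distinct points it equals $\mathbb V_\lambda$, since the fibres of $\mathbb V_\lambda$ there are irreducible. The ranks agree, so the quotient map is an isomorphism by (1). Lemma~\ref{lem:diag} gives $\mathbb G_\lambda\subset\rho_\lambda(\mathbb S_{\leq\lambda})$, and (3) forces equality for all $\lambda$.

Return to $X$, and let $P$ be the support of $\bx$. By (1) and (2), the bundle $\mathbb G_\lambda|_\bx$ is associated with a module $\langle Z(\nu)\rangle\otimes\langle Z(\nu')\rangle$. The cohomology in question is therefore that of
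\[
\vartheta(E')\otimes\vartheta(E)^{k-2}\otimes\vartheta(E'')
\]
on the stack of $E\in\fN$ with two modifications $E'$ and $E''$, bounded by $\nu$ and $\nu'$.

Read this stack as a chain starting from $E'$, and let $\nu^*$ be the coweight dual to $\nu$. For $k\geq3$ it is associated with the chain variety $Z(0,\nu^*,0,\dots,0,\nu')$ of length $k$, so Proposition~\ref{pro:vanish} applies. For $k=2$, forgetting $E$ gives a proper birational map onto the stack associated with $Z(0,\nu^*+\nu')$. Both stacks have rational singularities, so Proposition~\ref{pro:vanish} applies again.
\end{proof}

\subsection{Coinvariants}

Let $Y$ be a smooth projective variety and $\cF$ a perfect complex on $\fN\times Y$. Whenever the direct image below is perfect, put
\[
\sC(\cF)=\big(Rp_*(L^k\otimes\cF^\vee)\big)^\vee,
\]
with derived duals. This functor preserves exact triangles. By Grothendieck duality, applied twice, it commutes with direct image along morphisms $Y\to Y'$. Evaluation at $E\in\fN$ gives a natural map $\cF|_{\{E\}\times Y}\to\sC(\cF)$, compatible with these direct images.

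\begin{proof}[Proof of Theorem \ref{thm:sheaf}]
By Lemma~\ref{lem:coh} and Proposition~\ref{pro:weyl}, $\cC_\lambda=\sC(\mathbb G_\lambda)$ is a vector bundle with the stated fibres. Hence $\cC=\sC(\mathbb S)$ is a sheaf, filtered by the $\sC(\mathbb S_{\leq\lambda})$ with quotients $\iota_{\lambda*}\cC_\lambda$.

The derived direct image of $\mathbb S$ on $\fN$ is $\Sym^jR\Gamma(\End E\otimes K)$. Serre duality therefore gives
\begin{equation}\label{eq:global}
R\Gamma(X^{(j)},\cC)^*=R\Gamma\big(\fN,L^k\otimes\Sym^j(R\Gamma(\End E)[1])\big).
\end{equation}
Write $\fH=\fH_0\times H^0(K)$, where $\fH_0=T^*\fN$ is the trace-free locus. Since $g\geq2$, the stack $\fH_0$ is a reduced local complete intersection of the expected dimension \cite[\S\S1.1, 2.1]{BD}. Thus the Koszul complex $\Sym(R\Gamma(\End_0E)[1])$ resolves its structure sheaf.

The scalar endomorphisms contribute $\Sym H^1(\cO)\otimes(\C\oplus\C[1])$. The right hand side of \eqref{eq:global} is therefore
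\[
R\Gamma(\fH,L^k)_j\oplus R\Gamma(\fH,L^k)_{j-1}[1].
\]
The left hand side lies in degrees at most zero, for every $j$. Hence each $R\Gamma(\fH,L^k)_j$ is concentrated in degree zero, and $H^0(\cC)=R_j^*$.
\end{proof}

Let $U\subset X$ be open. A pair consisting of $E\in\fN$ and $\Phi\in H^0(U,\End E\otimes K)$ defines a section $c(E,\Phi)\in\cC(U^{(j)})$, namely the image of $\Phi^{\boxtimes j}$. For $U=X$ it is the evaluation functional on $R_j$ at $(E,\Phi)$. These functionals span $R_j^*$, because $\fH$ is reduced.

For distinct points $\bx\in U^\ell$, apply $\sC$ to the map $\mathbb S\to\iota_{\lambda*}(\mathbb V_\lambda|_\bx)$. This assigns to each $c\in\cC(U^{(j)})$ a \emph{correlation function} $c_\lambda(\bx)\in B_\lambda(\bx)^*$. By construction,
\begin{equation}\label{eq:corr}
\langle c(E,\Phi)_\lambda(\bx),\sigma\rangle=\Big\langle\sigma(E),\bigotimes_a\wedge^{\lambda_a}\Phi(x_a)\Big\rangle.
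\end{equation}

\begin{lemma}\label{lem:determined}
A section of $\cC$ over $U^{(j)}$ is determined by its correlation functions.
\end{lemma}

\begin{proof}
If $c$ lies in $\sC(\mathbb S_{\leq\lambda})$, then $c_\lambda(\bx)$ is the value at $\bx$ of its image in $\cC_\lambda$. As $\cC_\lambda$ is locally free, these values determine the image. Use descending induction on $\lambda$.
\end{proof}

\section{Instantons}\label{sec:inst}

Throughout this section $m\geq j$. We extend each $\lambda\in\mathcal P$ by zeros to a sequence of length $m$.

\subsection{A Family of Instantons}\label{sec:family}

The spectral sheaf $F$ has the resolution
\[
0\to\pi^*(E\otimes K^{-1})(-X_\infty)\to\pi^*E\to F\to0.
\]
Thus $\det R\Hom(\E,F)^{-1}=\vartheta(E\otimes C)$ for a class $C$ of rank $k$ depending only on $\E$. Now \eqref{eq:split} gives the splitting $L^k\boxtimes\Theta$ used in the introduction.

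Let $\fQ$ be the smooth stack of tuples $(V,\bx,u_0,u_1)$, where $V$ has rank $k$ and degree $d'+m$, $\bx\in X^m$, and
\[
u_0:V\to\cO_D,\qquad u_1:V\otimes K\to\cO_D,\qquad D=x_1+\dots+x_m.
\]
Since $\pi_*\cO(X_\infty)=\cO\oplus K^{-1}$, the pair $u=(u_0,u_1)$ is a complex $\pi^*V\to\pi^*\cO_D\otimes\cO(X_\infty)$ in degrees $0$ and $1$. Its derived dual is a sheaf $\E_u$, which is the extension
\begin{equation}\label{eq:ext}
0\to\pi^*V^*\to\E_u\to\pi^*\cO_D(D)\otimes\cO(-X_\infty)\to0
\end{equation}
with class $u$. If $u$ is non-zero at each point of $D$, then $\E_u$ is torsion-free and belongs to $\fI_m$. This condition fails only in codimension $2k$.

We have $R\Hom(\E_u,F)=R\Gamma(X,[E\otimes V\to E|_D])$, with differential
\begin{equation}\label{eq:psi}
1\otimes u_0+(1\otimes u_1)\circ(\Phi\otimes1).
\end{equation}
Hence a section of $\Theta$ pulls back to a section, on all of $\fQ$, of the line bundle $\vartheta(E\otimes V)\otimes\det H^0(E|_D)$. We again call this bundle $\Theta$. Elements of $I_{m,j}$ have degree $j$ in $u_1$.

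\begin{lemma}\label{lem:dense}
Pullback of sections from $\fI_m$ to $\fQ$ is injective.
\end{lemma}

\begin{proof}
By Serre duality and restriction to a general fibre, instantons satisfy $\Ext^2(\E,\E(-\mathfrak f))=0$. Torsion-free sheaves with this property and with fixed rank and Chern classes form a smooth irreducible stack \cite[Proposition 2]{Wa}. Its open substack $\fI_m$ is thus smooth and irreducible.

Consider the conditions that $R^1\pi_*\E=0$ and that $R^1\pi_*\E(-X_\infty)$, which has length $m$, is supported at $m$ distinct points. They are open and hold for a general $\E_u$. When they hold, the relative Beilinson sequence of $\E$ has the form \eqref{eq:ext}. So the family $\E_u$ is dominant.
\end{proof}

Over distinct points, $u$ consists of pairs of covectors $u^a=(u_0^a,u_1^a)$ at $x_a$. Permuting the points or rescaling a pair does not change $\E_u$. Hence each $s\in I_{m,j}$ is symmetric and has degree $n$ in every $u^a$. Write $s=\sum_\alpha s_\alpha$, where $s_\alpha$ has bidegree $(n-\alpha_a,\alpha_a)$ in $u^a$. By symmetry, the components $s_\lambda$ with $\lambda\in\mathcal P$ determine $s$.

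\begin{definition}
For $U\subset X$ open, let $I(U)$ be the space of sections $s$ of $\Theta$ over $\fQ|_{U^m}$ with the following properties.
\begin{itemize}
\item The section $s$ is symmetric, of degree $j$ in $u_1$, and of degree $n$ in each $u^a$.
\item Each $s_\lambda$ extends regularly over the configurations of distinct points in $U^\ell\times X^{m-\ell}$, where $\ell$ is the number of non-zero parts of $\lambda$.
\end{itemize}
\end{definition}

Elements of $I_{m,j}$ restrict to $I(U)$. Moreover, \eqref{eq:psi} defines $\theta_j(E,\Phi)$ over $U^m$ even if $\Phi$ is defined only on $U$.

\begin{proposition}\label{pro:relations}
The sections $\theta_j(E,\Phi)$, for $E\in\fN$ and $\Phi$ defined on $U$, belong to $I(U)$. They satisfy exactly the same linear relations as the sections $c(E,\Phi)\in\cC(U^{(j)})$.
\end{proposition}

\begin{proof}
We work over distinct points. Locally, represent $R\Gamma(E\otimes V)$ by a map of vector bundles $A^0\to A^1$, with restriction map $A^0\to\bigoplus_aE_{x_a}\otimes V_{x_a}$. The ranks of $A^0$ and $A^1$ differ by $nm$. The top exterior power of the combined map has a canonical component
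\[
\tau\in\vartheta(E\otimes V)\otimes\bigotimes_{a=1}^m\wedge^n(E_{x_a}\otimes V_{x_a}).
\]
The section $\theta$ is the image of $\tau$ under the $n$-th exterior powers of \eqref{eq:psi} at the $x_a$. At each point this exterior power factors as
\[
\wedge^n(E\otimes V)\xrightarrow{\ u\ }\bigoplus_i\wedge^{n-i}E\otimes\wedge^iE\otimes K^{-i}\longrightarrow\det E,
\]
where the second map applies $\wedge^i\Phi$ and takes the wedge product. The $i$-th summand is $\det E\otimes\End(\wedge^iE)\otimes K^{-i}$, and it carries degree $i$ in $u_1$. Taking $i=\lambda_a$ at $x_a$ turns $\tau$ into an element $\sigma_\lambda(V,u)\in B_\lambda(x_1,\dots,x_\ell)\otimes\Theta$, which depends regularly on $(V,\bx,u)$. By \eqref{eq:corr},
\begin{equation}\label{eq:component}
\theta_j(E,\Phi)_\lambda=\langle c(E,\Phi)_\lambda(x_1,\dots,x_\ell),\sigma_\lambda(V,u)\rangle.
\end{equation}
This involves $\Phi$ only at $x_1,\dots,x_\ell$, which proves the first assertion.

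By Lemma~\ref{lem:determined}, it remains to show that for fixed $\bx$ the $\sigma_\lambda(V,u)$ span $B_\lambda$. The Cauchy and Pieri formulas give
\begin{gather*}
\wedge^n(E\otimes V)=\bigoplus_\kappa\mathbf S_{\kappa^T}E\otimes\mathbf S_\kappa V,\\
\wedge^{n-i}E\otimes\wedge^iE=\bigoplus_\kappa\mathbf S_{\kappa^T}E,\qquad
\Sym^{n-i}V\otimes\Sym^iV=\bigoplus_\kappa\mathbf S_\kappa V.
\end{gather*}
Since $k\geq2$, both sums in the second line run over $\kappa=(n-b,b)$ with $0\leq b\leq\min(i,n-i)$. These are exactly the $\kappa$ for which $\mathbf S_\kappa\C^2$ contains the weight $(n-i,i)$.

Regard $\sigma_\lambda$ as a polynomial in $u$. It is then block diagonal for these decompositions, and its blocks are non-zero multiples of the corresponding components of $\tau$. By the Borel--Weil theorem, such a component is the section $\theta((E\otimes V)_y)$ with $y_i=-\kappa^T_{n+1-i}$ at each point. By (B) it is non-degenerate, so each summand of $B_\lambda$ lies in the span.
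\end{proof}

\subsection{Leading Components}

\begin{proposition}\label{pro:local}
Let $U$ be an affine open set on which $K$ and $\Lambda$ are trivial. Then the sections $\theta_j(E,\Phi)$, with $\Phi$ defined on $U$, span $I(U)$.
\end{proposition}

\begin{proof}
Fix trivializations of $K$ and $\Lambda$ on $U$. Let $0\neq s\in I(U)$, and let $\lambda\in\mathcal P$ be maximal with $s_\lambda\neq0$. By induction, it suffices to find an element of the span with the same $\lambda$-component and no higher components. We first bound the poles of $s_\lambda$, then transfer it to a stack of chains, and finally apply Proposition~\ref{pro:span}. Write $\Delta_{ab}$ for the divisor $x_a=x_b$, where $a<b$.

\paragraph*{First part.}
We claim that $s_\lambda$ has a pole of order at most $\lambda_a-\lambda_b$ along $\Delta_{ab}$. Near a general point of this divisor, $\cO_{x_a+x_b}$ is a direct factor of $\cO_D$. Let $s'$ be the part of $s$ which has degree $\lambda_c$ in $u_1^c$ for all $c\neq a,b$. It is regular there. Write $s'=\sum_is^{(i)}$ according to the degree $i$ in $u_1^b$. By symmetry and maximality of $\lambda$, only the values $\lambda_b\leq i\leq\lambda_a$ occur.

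Choose a local coordinate $z$, and put $\epsilon=z(x_b)-z(x_a)$. Multiplication of $u_1$ by $z-z(x_a)$ on the factor $\cO_{x_a+x_b}$ defines a regular vertical vector field $\partial$ on $\fQ$. It satisfies $\partial s^{(i)}=i\epsilon s^{(i)}$. Hence
\[
\prod_{i=\lambda_b+1}^{\lambda_a}(i\epsilon-\partial)\,s'=(\lambda_a-\lambda_b)!\;\epsilon^{\lambda_a-\lambda_b}\,s_\lambda
\]
is regular, as claimed.

\paragraph*{Second part.}
Let $\fW_m$ be the stack of points $\bx\in U^\ell\times X^{m-\ell}$ and diagrams
\[
W_0\subset W_1'\supset W_1\subset\dots\subset W'_m\supset W_m,
\]
where $W_0\in\fB$ and both inclusions into $W'_a$ have colength one at $x_a$. Let $\fW_\ell\to U^\ell$ be the stack of diagrams ending at $W_\ell$. These are iterated projective bundles over the product of $\fB$ with the base. The truncation map $\fW_m\to\fW_\ell$ is smooth and projective with connected fibres.

Let $\fQ'$ be the part of $\fQ$ over $U^\ell\times X^{m-\ell}$ where $u_0$ and $u_1$ are linearly independent at every point of $D$. We define $\gamma:\fQ'\to\fW_m$. The subsheaf $W_a\subset V$ consists of the sections killed by $u_1$ on $x_1+\dots+x_a$ and by $u_0$ on $x_{a+1}+\dots+x_m$. The subsheaf $W'_a$ is defined in the same way, with $x_a$ omitted.

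Over distinct points, $\gamma$ extends to the locus where all $u_0^a$ and $u_1^a$ are non-zero. There it is the quotient by the torus which rescales these $2m$ covectors.

The map $\gamma$ is also dominant over each $\Delta_{ab}$. Indeed, suppose that only $x_a$ and $x_b$ coincide. Near this point $x$, the diagram reads
\[
W_0\subset W'_a\supset W_a\subset W'_b\supset W_m.
\]
On a non-empty open set we have $W'_a\neq W'_b$, and $V=W'_a+W'_b$ satisfies $V/W_0\cong V/W_m\cong\cO_{2x}$. The two quotient maps then supply $u_0$ and $u_1$.

Let $E\in\fN$, and let $\be$ be a frame on $U$ inducing the chosen trivialization of $\Lambda$. Define a family $\cG=\cG(E,\be)$ over $\fW_\ell$ by gluing $\bigoplus_ie_i\otimes W_{\mu_i}$ on $U$ to $E\otimes W_0$ away from $x_1,\dots,x_\ell$. Put $D_i=x_1+\dots+x_{\mu_i}$. Over $\fQ'$, the maps $u_1$ and $u_0$ identify $(E\otimes V)/\cG$ on $U$ with
\[
\bigoplus_ie_i\otimes(\cO_{D_i}\oplus\cO_{D-D_i}).
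\]
Away from $x_1,\dots,x_\ell$ they identify it with $E|_D$. The determinant of the restriction map from $E|_D$ to this sheaf gives
\[
\delta:\Theta\longrightarrow\gamma^*\vartheta(\cG).
\]
It vanishes only on the $\Delta_{ab}$, and its order there is
\[
\#\{i:a\leq\mu_i<b\}=\lambda_a-\lambda_b.
\]

Over distinct points, $\cG$ is cut out at $x_a$ by $n-\lambda_a$ copies of $u_0^a$ and $\lambda_a$ copies of $u_1^a$. These numbers are the degrees of $s_\lambda$, so $\delta s_\lambda$ descends to a section of $\vartheta(\cG)$ there. By the first part and dominance, it has no pole along any $\Delta_{ab}$. It therefore extends over the smooth stack $\fW_m$. By properness, it descends to a section $\bar s$ on $\fW_\ell$.

For two choices of $(E,\be)$, the ratio of the maps $\delta$ is invariant under the torus and has neither zeros nor poles. It descends in the same way to an isomorphism on $\fW_\ell$. We use these isomorphisms to identify all the $\vartheta(\cG)$, so that $\bar s$ is independent of choices.

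\paragraph*{Third part.}
Fix $\bx\in U^\ell$, with coincidences allowed. The fibre of $\fW_\ell$ over $\bx$ maps properly and birationally onto a stack of chains $\fZ$, by
\[
W_\bullet\longmapsto(W_0;W_{\mu_n},\dots,W_{\mu_1}).
\]
As $\fZ$ is normal, this does not change the space of sections. On this fibre, $\cG$ depends only on a finite jet of $\be$ at $\bx$. Every such jet comes from a frame on $U$, since $\SL_n$ of an Artinian ring is generated by elementary matrices. By Proposition~\ref{pro:span}, the $\theta(\cG(E,\be))$ span the sections on the fibre.

That space is finite dimensional by Lemma~\ref{lem:coh}. Choose $\eta_1,\dots,\eta_N$ among the $\theta(\cG(E,\be))$ which restrict to a basis. Choose local sections $p_1,\dots,p_N$ of $\fW_\ell\to U^\ell$ near $\bx$ for which the matrix $(\eta_i(p_b))$ is invertible. Subtract from $\bar s$ a combination of the $\eta_i$, with coefficients regular at $\bx$, so that the difference vanishes along every $p_b$.

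Suppose the difference is non-zero. Its initial term along the fibre is a non-zero element of $\mathfrak m_\bx^c/\mathfrak m_\bx^{c+1}$ tensored with the sections on the fibre, for some $c$. This term vanishes at all $p_b(\bx)$, which is impossible. Since $\bx$ was arbitrary and $U^\ell$ is affine, $\bar s$ lies in the $\cO(U^\ell)$-span of the $\theta(\cG(E,\be))$.

By the description of $\cG$ over distinct points, $\delta^{-1}\theta(\cG(E,\be))=\langle\sigma_\lambda(E),w\rangle$, where $w$ is attached to $\be$ as in Lemma~\ref{lem:diag}. We obtain a finite sum
\[
s_\lambda=\sum_\beta h^\beta(x_1,\dots,x_\ell)\,\langle\sigma_\lambda(E_\beta),w_\beta\rangle,\qquad h^\beta\in\cO(U^\ell).
\]
Both $s_\lambda$ and the brackets are $\mathfrak S_\lambda$-invariant. After averaging, we may assume $h^\beta\in\cO(U^\lambda)$, and then that each $h^\beta$ has the product form of Lemma~\ref{lem:diag}.

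By that lemma and \eqref{eq:component}, each summand is the $\lambda$-component of the coefficient of $t_1^{\mu_1}\cdots t_n^{\mu_n}$ in
\[
\theta_j\big(E_\beta,\diag(t_1h_1,\dots,t_nh_n)\,\omega\big),
\]
and this coefficient has no higher components. By interpolation in the $t_i$, it lies in the required span.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The map $\SD$ sends $c(E,\Phi)$ to $\theta_j(E,\Phi)$, and the $c(E,\Phi)$ with $(E,\Phi)\in\fH$ span $R_j^*$. Proposition~\ref{pro:relations} for $U=X$ shows that $\SD$ is injective.

Let $s\in I_{m,j}$. For each $U$ as in Proposition~\ref{pro:local}, write $s=\sum_\beta a_\beta\,\theta_j(E_\beta,\Phi_\beta)$ over $U^m$, and put
\[
c_U=\sum_\beta a_\beta\,c(E_\beta,\Phi_\beta)\in\cC(U^{(j)}).
\]
By Proposition~\ref{pro:relations} for $U\cap U'$, the sections $c_U$ and $c_{U'}$ agree on $U^{(j)}\cap U'^{(j)}=(U\cap U')^{(j)}$. The sets $U^{(j)}$ cover $X^{(j)}$. So the $c_U$ glue to an element $c$ of $H^0(\cC)$, which is $R_j^*$ by Theorem~\ref{thm:sheaf}. Proposition~\ref{pro:relations} gives $\SD(c)=s$ over $U^m$, and Lemma~\ref{lem:dense} gives $\SD(c)=s$ on $\fI_m$.
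\end{proof}

\section{Moduli Spaces and the Hitchin Index}\label{sec:index}

\begin{proof}[Proof of Corollary \ref{cor:span}]
The span of the $\theta(\,\cdot\,,\E)$ with $\E\in\fI_m$ is $\To$-stable, so it contains their homogeneous parts. For $j\leq m$, the parts of degree $j$ span $R_j$ because $\SD$ is injective. The assertions about $I_{m,j}$ follow because $\SD$ is bijective and evaluations span $R_j^*$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:index}]
We first recall why $H^0(\fH_0,L^k)=H^0(\mathcal M,\mathcal L^{k/n})$. Unstable Higgs bundles have reducible characteristic polynomial. The polynomials with factors of degrees $n_1$ and $n_2$ have codimension $2n_1n_2(g-1)-1$ in the Hitchin base. The Hitchin map on the Cohen--Macaulay stack $\fH_0$ is flat \cite{BD}. So Hartogs' theorem gives the equality unless $g=n=2$. In that case we use the quantization theorem of \cite{HL}; its weight computation on the unstable strata is unchanged by fixing the determinant.

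The bundle $\mathcal L$ is relatively ample over the affine Hitchin base, and $\mathcal M$ has trivial canonical bundle. Hence $\mathcal L^{k/n}$ has no higher cohomology, by relative Kodaira vanishing. We obtain
\[
\bigoplus_jR_j=H^*(\mathcal M,\mathcal L^{k/n})\otimes\Sym H^1(X,\cO)
\]
as graded representations of $f$. The section $\theta$ is canonical, so $\SD$ is $f$-equivariant. Theorem~\ref{thm:main} gives $\tr(f\mid R_j)=\tr(f^{-1}\mid I_{m,j})$ for $j\leq m$, and the formula follows.
\end{proof}

Finally, we compare $\fI_m$ with the usual moduli spaces of sheaves.

\begin{proposition}\label{pro:stable}
Let $m\geq1$, and let $H=X_\infty+N\mathfrak f$ with $N\gg0$. The $H$-slope-stable sheaves with the given rank and Chern classes form an open substack of $\fI_m$ whose complement has codimension at least two. Hence $H^0(\fI_m,\Theta)$ is the space of sections of $\Theta$ on their moduli space.
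\end{proposition}

\begin{proof}
Choose $N$ so that no wall separates $H$ from $\mathfrak f$. Then stable sheaves are semistable, hence trivial, on the general fibre \cite[\S\S4.C, 5.3]{HuL}.

Conversely, all subsheaves of an instanton $\E$ have non-positive fibre degree. Those of negative fibre degree do not destabilize $\E$ once $N$ is increased sufficiently, and increasing $N$ crosses no wall. So if $\E$ is not stable, there is a sequence $0\to\E_1\to\E\to\E_2\to0$ of torsion-free sheaves, trivial on the general fibre, with $\mu_H(\E_1)\geq\mu_H(\E_2)$.

Let $k_i$ and $m_i\geq0$ be their ranks and second Chern classes, so that $m_1+m_2=m$. All groups $\Ext^2(\E_a,\E_b)$ vanish. Such sheaves $\E$ therefore have codimension at least
\[
-\chi(\E_1,\E_2)\geq k_1k_2(g-1)+k_1m_2+k_2m_1\geq2.
\]
The last assertion follows since $\fI_m$ is smooth and scalars act trivially on $\Theta$.
\end{proof}

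\end{document}
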